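\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
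\newcommand{\KL}{\operatorname{KL}}
\newcommand{\GS}{\operatorname{GS}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{The dynamical phase transition for the spectral gap of spherical $p$-spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the onset of exponentially slow mixing for the Langevin dynamics of the spherical $p$-spin glass, for every $p\geq3$. The spectral gap is exponentially small if and only if the temperature is below the explicit value predicted by Barrat, Burioni and M\'ezard. In an interval of temperatures below the transition, we also compute the exponential rate of the gap. It equals the Thouless--Anderson--Palmer (TAP) free energy barrier around the ground state. The main step is to show that every almost stationary law of the dynamics obeys the radial TAP equation, however small its Gibbs weight and however it depends on the disorder. This allows us to differentiate the gap in the temperature.
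\end{abstract}

\maketitle

\section{Introduction}

This paper determines the temperature at which the Langevin dynamics of the spherical $p$-spin glass becomes exponentially slow. It also gives the exact exponential order of the relaxation time just below that temperature.

Upper bounds on the spectral gap of mean field spin glasses come from free energy barriers. Gheissari and Jagannath \cite{GJ19} showed that the gap of the spherical $p$-spin model is of order one at sufficiently high temperature and exponentially small at sufficiently low temperature. Ben Arous and Jagannath \cite{BJ18} produced barriers for the overlap of two replicas in a large class of models. They defined the dynamical transition $\beta_d$ as the point where the gap becomes exponentially small, and proved for these models that it occurs no later than the static transition $\beta_s$. In \cite{BJ24} they showed, for $p\geq4$, that the spherical model is already slow beyond an earlier point $\beta_{BBM}$, predicted by Barrat, Burioni and M\'ezard \cite{BBM96}, and they raised the question of the sharp boundary. For Ising spins, bottlenecks of a similar kind were found in \cite{Sel25,KW26}.

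Much less is known in the other direction, since one has to rule out every bottleneck, including those of exponentially small Gibbs weight. For the Sherrington--Kirkpatrick model, a gap throughout the high temperature phase was announced in \cite{OAI26}. For spherical models with $p\geq3$, the lower bounds on the gap that we know of are perturbative. The weak Poincar\'e inequalities of \cite{HMRW25} reach lower temperatures, but they disregard rare sets, and rare sets are what cause the transition. To our knowledge, neither $\beta_d$ nor a nonzero value of $\lim N^{-1}\log\lambda_1$ had been determined for any $p\geq3$.

Our approach is as follows. The derivative of $\log\lambda_1$ in the inverse temperature is the difference between the mean energies of two probability measures built from the first eigenfunction. Both measures are almost stationary for the dynamics. We show that \emph{every} almost stationary measure obeys the radial TAP equation. Above the predicted temperature this equation has only the trivial solution. The two energies then agree to leading order, and $\log\lambda_1$ remains $o(N)$.

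The difficulty is that these measures depend on the disorder in an unknown way. The observation that resolves it is that a starting point carries only $O(N)$ bits of information about the disorder, while a stationary trajectory can be followed for an arbitrarily long time $T$. Gaussian integration by parts, averaged along the trajectory, is therefore valid from any starting point, with an error that vanishes as $T\to\infty$.

That metastable states should be TAP states is a classical idea in physics \cite{KPV93,BBM96,Bir99,BK01}. Dynamical equations were derived rigorously for initial data independent of the disorder in \cite{BDG06}, and for initial data near typical critical points in \cite{DS20}. Combining Girsanov's formula with a Gaussian average over the disorder goes back to \cite{BG95}. Almost stationary laws were studied, as locally stationary distributions, in \cite{LMRRW24}. The analysis of bands around critical points in Section~\ref{sec:barriers} follows Subag \cite{Sub17a,Sub17b} and \cite{BJ24}.

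\subsection{Main results}

Fix $p\geq3$. Let $\cS_N$ be the sphere of radius $\sqrt N$ in $\R^N$. For $x,y\in\R^N$, write $R(x,y)=x\cdot y/N$ and $\norm{x}^2=R(x,x)$. The Hamiltonian is
\[
H(x)=N^{-(p-1)/2}\,g\cdot x^{\otimes p},
\]
where $g\in(\R^N)^{\otimes p}$ has independent standard Gaussian entries. Thus $\E H(x)H(y)=NR(x,y)^p$. The Gibbs measure is proportional to $e^{\beta H}dx$, where $dx$ is the normalized volume measure. The Langevin dynamics has generator $\Delta+\beta\nabla H\cdot\nabla$, and $\lambda_1$ denotes its spectral gap.

By \cite{ABC13,Sub17a}, $\max H/N$ converges in probability to a constant $E_0$, and $E_0>E_\infty=2\sqrt{(p-1)/p}$. The TAP free energy along the ray through a ground state is
\begin{equation}\label{eq:F}
F(r)=\beta E_0r^p+\frac12\log(1-r^2)+\frac{\beta^2}{2}\left(1-r^{2p}-p(1-r^2)r^{2p-2}\right),\qquad 0\leq r<1.
\end{equation}
Its derivative is
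\begin{equation}\label{eq:Fprime}
F'(r)=\frac{r}{1-r^2}\left(pE_0z-1-p(p-1)z^2\right),\qquad z=z(r)=\beta(1-r^2)r^{p-2}.
\end{equation}
The smaller root of this quadratic in $z$ is
\[
z_0=\frac{E_0-\sqrt{E_0^2-E_\infty^2}}{2(p-1)}<\frac1{\sqrt{p(p-1)}}.
\]
The function $z(r)$ increases up to $r_c=\sqrt{1-2/p}$ and then decreases. Define $\beta_{BBM}<\beta_1$ as the values of $\beta$ at which $z(r_c)$ equals $z_0$ and $1/\sqrt{p(p-1)}$, respectively. Explicitly,
\[
\beta_{BBM}=\frac p2\Big(\frac{p}{p-2}\Big)^{(p-2)/2}z_0 .
\]
For $\beta>\beta_{BBM}$, let $r_-<r_+$ be the two solutions of $z(r)=z_0$. Then $r_+$ is a strict local maximum of $F$, and the \emph{barrier}
\[
B(\beta)=F(r_+)-\min_{0\leq r\leq r_+}F(r)
\]
is positive. For $\beta\leq\beta_1$ it equals $F(r_+)-F(r_-)$.

Our first result identifies the transition.

\begin{thm}\label{thm:main}
Let $p\geq3$.
\begin{enumerate}
\item If $\beta\leq\beta_{BBM}$, then $\frac1N\log\lambda_1\to0$ in probability.
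\item If $\beta>\beta_{BBM}$, then $\prob\big(\frac1N\log\lambda_1\leq-B(\beta)+\eps\big)\to1$ for every $\eps>0$.
\end{enumerate}
In particular, $\beta_d=\beta_{BBM}$.
\end{thm}

The new statement here is the first one. For $p\geq4$, exponential slowness in the second regime is due to \cite{BJ24}. We give a proof because we need the case $p=3$ and the value of the exponent. Near the transition, this exponent is exact.

\begin{thm}\label{thm:rate}
For every $p\geq3$ there is a $\beta_2>\beta_{BBM}$ such that, for $\beta\in(\beta_{BBM},\beta_2)$,
\[
\frac1N\log\lambda_1\to-B(\beta)\qquad\text{in probability.}
\]
\end{thm}

A Taylor expansion of \eqref{eq:Fprime} shows that $B(\beta)$ vanishes like a constant times $(\beta-\beta_{BBM})^{3/2}$.

Above the transition temperature, the energy relaxes on a time scale that does not grow with $N$, uniformly in the starting point. Let $(Y_t)$ denote the Langevin dynamics, and let $E_x$ be its expectation from $x$, given $H$.

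\begin{thm}\label{thm:energy}
If $\beta<\beta_{BBM}$ and $T_N\to\infty$, then
\[
\sup_{x\in\cS_N}\frac1{T_N}\int_0^{T_N}E_x\Big|\frac{H(Y_t)}N-\beta\Big|\,dt\to0\qquad\text{in probability.}
\]
\end{thm}

\noindent\textbf{Dynamical phase transitions.}
For $p=3$ we have $\beta_d\approx0.894$. This should be compared with the predicted shattering transition, at about $1.155$, and with $\beta_s\approx1.207$. Our results concern the exponential scale, as does the definition of $\beta_d$. They leave two questions open.

\begin{quest}
Is $\lambda_1$ bounded below uniformly in $N$ when $\beta<\beta_{BBM}$?
\end{quest}

\begin{quest}
Can one take $\beta_2=\beta_1$ in Theorem~\ref{thm:rate}?
\end{quest}

\subsection{Outline of the paper}
Section~\ref{sec:general} contains two deterministic lemmas. The first bounds the derivative of the gap by almost stationary laws, and the second describes the trajectories of such laws. In Section~\ref{sec:tap} we prove the TAP equation. We allow an extra potential, which will later be used to fill in the metastable wells. In Section~\ref{sec:fast} we deduce the first part of Theorem~\ref{thm:main} and Theorem~\ref{thm:energy}. In Section~\ref{sec:barriers} we study the deepest wells and prove the second part of Theorem~\ref{thm:main} and Theorem~\ref{thm:rate}.

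\section{Spectral gap bounds through almost stationary laws}\label{sec:general}

We write $\nabla$ for the spherical gradient, $D$ for the Euclidean gradient and $\abs\cdot$ for the Euclidean norm. We write $a\lesssim b$ if $a\leq Kb$ for a constant $K$ that does not depend on $N$ or on the parameters $\gamma$ and $T$ introduced in Section~\ref{sec:tap}.

For a smooth function $U$ on $\cS_N$, let $L_U=\Delta+\nabla U\cdot\nabla$. Let $\pi_U\propto e^Udx$ be its reversible measure, $P_t$ its semigroup and $\lambda_1(U)$ its gap. The drift is
\[
b(x)=L_U\id(x)=\nabla U(x)-(1-1/N)x.
\]
We call $U$ \emph{$K$-regular} if its Hessian has operator norm at most $K$, the map $b$ is $K$-Lipschitz, and $\norm b\leq K$. By a \emph{law} we mean a probability measure $\nu$ with a smooth positive density, which we also denote by $\nu$. Its relative Fisher information is
\[
I(\nu\,|\,U)=\int\abs{\nabla\log\nu-\nabla U}^2d\nu .
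\]
This is a convex function of $\nu$. We think of $\nu$ as almost stationary when $I(\nu\,|\,U)=o(N)$.

We will use the Holley--Stroock bound \cite{HS87}, which is immediate from the Rayleigh quotient:
\begin{equation}\label{eq:HS}
\abs{\log\lambda_1(U)-\log\lambda_1(U')}\leq\osc(U-U').
\end{equation}

\begin{lem}\label{lem:derivative}
Let $U$ be $K$-regular. For each $s\in[0,1]$ we have $\lambda_1(sU)\lesssim1$. Moreover, there are laws $\nu,\nu'$ with $I(\nu\,|\,sU)+I(\nu'\,|\,sU)\lesssim1$ such that, whenever the derivative exists,
\[
\Big|\frac d{ds}\log\lambda_1(sU)\Big|\leq\Big|\int U\,d\nu-\int U\,d\nu'\Big|+O(1).
\]
The constants depend only on $K$.
\end{lem}

\begin{proof}
Write $\pi=\pi_{sU}$ and $\lambda=\lambda_1(sU)$. Let $b$ be the drift of $L_{sU}$ and $\bar x$ the mean of $\pi$. Integration by parts gives
\[
N-1=\sum_i\int\abs{\nabla x_i}^2d\pi=-\int(x-\bar x)\cdot b\,d\pi\lesssim\Big(N\sum_i\Var_\pi x_i\Big)^{1/2}.
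\]
Testing the Rayleigh quotient with the coordinates then yields $\lambda\lesssim1$.

Let $f$ be an eigenfunction for $\lambda$ with $\int f^2d\pi=1$. The Rayleigh quotient of $f$ for $L_{s'U}$ is a smooth function of $s'$. It bounds $\lambda_1(s'U)$ from above, with equality at $s'=s$, so the two derivatives agree at $s$. Since $\int f\,d\pi=0$, this gives
\[
\frac d{ds}\log\lambda_1(sU)=\int U\,\frac{\abs{\nabla f}^2}{\lambda}\,d\pi-\int Uf^2\,d\pi .
\]
The measure $f^2\pi$ has Fisher information at most $4\lambda$. By Bochner's formula,
\[
\int\abs{\nabla^2f}_{HS}^2\,d\pi\leq\lambda^2+K\lambda,
\]
so the measure $\lambda^{-1}\abs{\nabla f}^2\pi$ has Fisher information at most $4(\lambda+K)$. To make the densities positive, mix each measure with $\pi$, giving $\pi$ the weight $1/N$. This does not increase the Fisher information, and it changes the mean of $U$ by at most $\osc U/N\lesssim1$.
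\end{proof}

To study a law $\nu$, we use the stationary diffusion $(X_t)$ with generator $\Delta+\nabla\log\nu\cdot\nabla$. We call it the \emph{$\nu$-diffusion}. It is reversible. By the spectral theorem, for smooth $f:\cS_N\to\R^d$,
\begin{equation}\label{eq:conserved}
E\abs{f(X_t)-f(X_s)}^2\leq2\abs{t-s}\int\abs{\nabla f}_{HS}^2\,d\nu,
\end{equation}
and $t\mapsto E\,f(X_0)\cdot f(X_t)$ is non-negative and non-increasing. In particular, a real function with Lipschitz constant $O(N^{-1/2})$ is asymptotically conserved on bounded time intervals.

The next lemma says that overlaps along an almost stationary trajectory depend only on the time difference. Define
\[
c_r(x)=R(x,P_r\id(x)),\qquad \dot c_r(x)=\partial_rc_r(x)=R(x,P_rb(x)).
\]
Then $c_0=1$, $\abs{c_r}\leq1$ and $\abs{\dot c_r}\leq K$.

\begin{lem}\label{lem:tti}
Let $U$ be $K$-regular. The functions $c_r$ and $\dot c_r$ have Lipschitz constants $O(N^{-1/2})$. For all $s,t\geq0$, in either order,
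\[
E\big|R(X_s,X_t)-c_{\abs{t-s}}(X_0)\big|+E\big|R(X_s,b(X_t))-\dot c_{\abs{t-s}}(X_0)\big|=O\bigg(\sqrt{\frac{1+I(\nu\,|\,U)}N}\bigg).
\]
The constants depend only on $K$ and on the times involved.
\end{lem}

\begin{proof}
The operator $L_U$ has Bakry--\'Emery curvature at least $-K$. Hence $\abs{\nabla P_rf}\leq e^{Kr}P_r\abs{\nabla f}$, and $P_r(x,\cdot)$ satisfies a logarithmic Sobolev inequality with a constant depending only on $K$ and $r$ \cite[Chapters 3 and 5]{BGL14}.

For fixed $x$, the functions $R(x,\cdot)$ and $R(x,b(\cdot))$ have Lipschitz constants $O(N^{-1/2})$. The gradient bound therefore gives the first claim. By Herbst's argument, these two functions are sub-Gaussian under $P_r(x,\cdot)$, with variance $O(1/N)$ and with means $c_r(x)$ and $\dot c_r(x)$.

By Girsanov's theorem, the relative entropy of the law of $X_r$ given $X_0$ with respect to $P_r(X_0,\cdot)$ has mean at most $rI(\nu\,|\,U)/4$. The entropy inequality now gives the stated bound for $(s,t)=(0,r)$. By stationarity and reversibility, $(X_s,X_t)$ has the law of $(X_0,X_{\abs{t-s}})$. This gives the bound for all $s,t$, with $X_s$ in place of $X_0$ as the argument of $c$ and $\dot c$. Finally, \eqref{eq:conserved} allows us to replace that argument by $X_0$.
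\end{proof}

\section{The TAP equation for almost stationary laws}\label{sec:tap}

Let $J$ be the symmetric $p$-linear form with $J(x,\dots,x)=H(x)/N$. Throughout, $\Omega_N$ denotes an event with $\prob(\Omega_N)\to1$ on which $\max_{\cS_N}\abs H\lesssim N$. By polarization, on $\Omega_N$ we have
\begin{equation}\label{eq:J}
\abs{J(y_1,\dots,y_p)}\lesssim\norm{y_1}\cdots\norm{y_p}.
\end{equation}

\begin{defn}
A \emph{penalty} is a function on the ball $\{\norm y\leq1\}$ of the form
\[
V(y)=-N\psi\Big(\sum_{x\in\cX}\varphi(R(y,x))\Big).
\]
Here $\varphi$ and $\psi$ are smooth, non-decreasing and independent of $N$, with $\psi(0)=0$ and $\varphi=0$ on $(-\infty,2r_0]$ for some $r_0>0$. The finite set $\cX\subset\cS_N$ may depend on $H$. On $\Omega_N$, it is required to satisfy $R(x,x')\leq r_0^2/2$ for distinct $x,x'\in\cX$.
\end{defn}

The choice $V=0$ is allowed, and it is all that is needed for Theorem~\ref{thm:main}.

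If $n$ points of $\cX$ have overlap at least $r_0$ with some $y$ in the ball, then Cauchy--Schwarz gives $n^2r_0^2\leq n+n^2r_0^2/2$. Thus $n\leq2/r_0^2$. It follows that
\begin{equation}\label{eq:V}
\norm{DV}\lesssim1,\qquad\abs{D^2V}_{HS}\lesssim1,\qquad R(y,DV(y))\leq0.
\end{equation}
Together with \eqref{eq:J}, this shows that $U=\beta H+V$ is $K$-regular on $\Omega_N$ for some constant $K$.

For $m$ in the ball, put $q=\norm m^2$ and define
\begin{align*}
\Gamma(m)&=(1-q)R(m,DU(m))-q-\beta^2p(p-1)(1-q)^2q^{p-1},\\
\cE(m)&=H(m)/N+\beta\left(1-q^p-p(1-q)q^{p-1}\right).
\end{align*}
The equation $\Gamma(m)=0$ is the radial TAP equation, and $\cE(m)$ is the TAP prediction for the energy of a state centered at $m$.

Let $\nu$ be a law that depends measurably on $g$. Let $\Q$ be the joint distribution of $g$, conditioned on $\Omega_N$, and of the $\nu$-diffusion. For $\gamma\in(0,1)$, define the moving average
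\[
m_s=e^{-\gamma s}X_0+\gamma\int_0^se^{-\gamma(s-t)}X_t\,dt,\qquad \tau_s=X_s-m_s.
\]
Equivalently, $m_s$ is the mean of $X_{(s-\theta)_+}$ over an exponential variable $\theta$ of rate $\gamma$. For $T\geq2$, write $\av f=T^{-1}\int_0^Tf_s\,ds$. We write $A\approx A'$ if, for every $\eps>0$,
\[
\lim_{\gamma\to0}\limsup_{T\to\infty}\limsup_{N\to\infty}\Q(\abs{A-A'}>\eps)=0.
\]
The goal of this section is the following theorem, which holds at every temperature.

\begin{thm}\label{thm:tap}
Let $\beta\geq0$, let $V$ be a penalty, and suppose that $\E[I(\nu\,|\,U)\mid\Omega_N]=o(N)$. Then every sequence of values of $N$ has a subsequence along which
\[
\av{\Gamma(m)}\approx0,\qquad H(X_0)/N\approx\av{\cE(m)},\qquad V(X_0)/N\approx\av{V(m)}/N .
\]
\end{thm}

We work under these hypotheses for the rest of the section.

\subsection{The correlation function}
Let $C_N(r)=c_r(X_0)$. These functions are uniformly bounded and uniformly Lipschitz. We pass to a subsequence along which $C_N$ converges in law, for the locally uniform topology, to a random Lipschitz function $C$ with $C(0)=1$. By Lemma~\ref{lem:tti}, for fixed $s$ and $t$,
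\begin{equation}\label{eq:tti}
R(X_s,X_t)-C_N(\abs{t-s})\to0,\qquad R(X_s,b(X_t))-C_N'(\abs{t-s})\to0
\end{equation}
in $L^1(\Q)$. All of these quantities are bounded, so \eqref{eq:tti} may be used inside time integrals.

\begin{lem}\label{lem:monotone}
Almost surely, $C$ is non-negative and non-increasing.
\end{lem}

\begin{proof}
Let $\chi$ be a smooth function of finitely many values $c_{r_1}(x),\dots,c_{r_n}(x)$. The function
\[
t\mapsto\E_\Q\big[\chi(X_0)\chi(X_t)R(X_0,X_t)\big]
\]
is non-negative and non-increasing, by reversibility. By \eqref{eq:conserved} and \eqref{eq:tti}, it converges to $\E[\chi(C)^2C(t)]$. Since $\chi$ is arbitrary and $C$ is continuous, the claim follows.
\end{proof}

Let $q=C(\infty)\in[0,1]$. Its counterpart at finite $N$ is $q_N=C_N(1/\gamma)$. As $\gamma\to0$, independent exponential variables of rate $\gamma$ and their differences tend to infinity in absolute value, in probability. Hence \eqref{eq:tti} gives
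\begin{equation}\label{eq:q}
\av{\abs{\norm m^2-q_N}}\approx0,\qquad\av{\abs{R(m,X)-q_N}}\approx0 .
\end{equation}

Next we check that the force exerted by the penalty is constant along the trajectory.

\begin{lem}\label{lem:force}
We have $\E_\Q\abs{DV(X_t)-DV(X_0)}^2\lesssim t$. Moreover, for fixed $s$ and $\gamma$, and for $y=X_s$ or $y=m_s$, the quantities
\[
\norm{DV(y)-DV(X_0)},\qquad R(DV(X_0),y-X_0),\qquad (V(y)-V(X_0))/N
\]
tend to zero in $L^1(\Q)$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:conserved} and \eqref{eq:V}. For the second, let $\chi$ be smooth, zero on $(-\infty,r_0]$, and strictly increasing afterwards. Apply \eqref{eq:conserved} to the vector $(\chi(R(\cdot,x)))_{x\in\cX}$, whose gradient has squared Hilbert--Schmidt norm $O(1/N)$. This gives
\[
Z_t=\max_{x\in\cX}\big|R(X_t,x)\vee r_0-R(X_0,x)\vee r_0\big|\to0\qquad\text{in }L^1(\Q).
\]
If $R(X_0,x)\geq2r_0$, then $\abs{R(X_t-X_0,x)}\lesssim Z_t$. Otherwise $R(X_t,x)\leq2r_0+Z_t$. These bounds pass to $m_s$, with $Z_t$ replaced by its average. The functions $\varphi$ and $\varphi'$ are Lipschitz on $[-1,1]$ and vanish below $2r_0$, and only boundedly many terms of $V$ are nonzero at any point. The claim follows.
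\end{proof}

\subsection{Integration by parts along a trajectory}
For a tensor $u$, let $H_u$ be the Hamiltonian with $g$ replaced by $u$. Define
\begin{align*}
\varrho(u)&=\frac1{2N}\Big(H_u(X_T)-H_u(X_0)-\int_0^TL_UH_u(X_t)\,dt\Big),\\
v(u)&=\frac1N\Big(\abs u^2+\frac{\beta^2}2\int_0^T\abs{\nabla H_u(X_t)}^2dt\Big).
\end{align*}
The functional $\varrho$ is linear in $u$. The following lemma is the only place in this section where we use that the disorder is Gaussian.

\begin{lem}\label{lem:ibp}
Let $u$ be any tensor that is a measurable function of the path $(X_t)_{t\leq T}$. On an extension of the probability space,
\[
\Big|\frac{g\cdot u}N-\beta\varrho(u)\Big|\leq W\sqrt{v(u)},\qquad\text{where}\quad\limsup_{N\to\infty}\E_\Q W^2\lesssim\log T.
\]
\end{lem}

\begin{proof}
We compare $\Q$ with a reference measure $\prob_0$ on triples $(g,h,X)$. Under $\prob_0$, the tensor $g$ and the vector $h\in\R^N$ are standard Gaussian, $X_0$ is uniform, and the three are independent. Given these, $X$ is the diffusion with generator $\Delta+w\cdot\nabla$, where $w(x)=\nabla(\beta H(x)+h\cdot x)$.

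By Girsanov's theorem, the conditional density of $g$ given $(h,X)$ is proportional to $e^{\ell(g)}$, with
\[
\ell(g)=-\frac{\abs g^2}2+\frac12\int_0^Tw(X_t)\cdot dM_t-\frac14\int_0^T\abs{w(X_t)}^2dt,\qquad dM_t=dX_t-\Delta\id(X_t)\,dt.
\]
This is a quadratic function of $g$. Conditionally on $(h,X)$, the directional derivative $\partial_u\ell(g)$ is therefore a centered Gaussian variable with variance $-\partial_u^2\ell=Nv(u)$. For deterministic $u$, It\^o's formula gives
\begin{equation}\label{eq:score}
\partial_u\ell=-g\cdot u+\frac\beta2\Big(H_u(X_T)-H_u(X_0)-\int_0^T(\Delta+w\cdot\nabla)H_u(X_t)\,dt\Big).
\end{equation}
Both sides are linear in $u$, so \eqref{eq:score} holds for all $u$ simultaneously. Let $\zeta=\partial_u\ell/\sqrt{Nv(u)}$ for our path dependent $u$, with $\zeta=0$ if $u=0$. Then $\E_{\prob_0}e^{\zeta^2/4}\leq\sqrt2$, and the entropy inequality gives
\begin{equation}\label{eq:entropy}
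\E_\Q\zeta^2\leq4\KL(\Q\,|\,\prob_0)+2 .
\end{equation}
Here we extend $\Q$ by setting $h=DV(X_0)+T^{-1/2}h'$, where $h'$ is an independent standard Gaussian vector.

We bound the relative entropy by the chain rule, which produces four terms.
\begin{itemize}
\item Conditioning on $\Omega_N$ costs $o(1)$.
\item The law of $X_0$ costs $\E_\Q\KL(\nu\,|\,dx)$. By the logarithmic Sobolev inequality on $\cS_N$, this is at most a constant times $\E_\Q\int\abs{\nabla\log\nu}^2d\nu\lesssim N$.
\item The law of $h$ costs $O(N\log T)$, by \eqref{eq:V}.
\item The path costs $\frac14\E_\Q\int_0^T\abs{\nabla\log\nu-w}^2(X_t)\,dt$. Up to a constant, this is at most $T\,\E_\Q I(\nu\,|\,U)+\E_\Q\Xi$, where $\Xi=\int_0^T\abs{h-DV(X_t)}^2dt$.
\end{itemize}
By Lemma~\ref{lem:force}, $\E_\Q\Xi\lesssim N+T^2$. Thus $\limsup_NN^{-1}\KL(\Q\,|\,\prob_0)\lesssim\log T$.

Finally, replacing $w$ by $\nabla U$ in \eqref{eq:score} changes the right side by at most $\sqrt{Nv(u)\,\Xi}$, by Cauchy--Schwarz. The lemma follows from \eqref{eq:entropy}, with $W=(\abs\zeta+\sqrt\Xi)/\sqrt N$.
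\end{proof}

We apply this to tensors built from the trajectory. Let $[y_1,\dots,y_p]$ denote the symmetrization of $N^{-(p-1)/2}y_1\otimes\dots\otimes y_p$. For $u=[y_1,\dots,y_p]$,
\[
g\cdot u=NJ(y_1,\dots,y_p),\qquad H_u(x)=N\prod_jR(y_j,x).
\]
For $0\leq k\leq p$, let
\[
u_k=\av{[X,\dots,X,m,\dots,m]},\qquad a_k=g\cdot u_k/N,
\]
where $X_s$ appears $k$ times and $m_s$ appears $p-k$ times. In particular, $a_0=\av{H(m)}/N$ and $a_p=\av{H(X)}/N$.

\begin{lem}\label{lem:response}
For $0\leq k\leq p$, we have $\varrho(u_k)\approx\rho_k(q_N)$, where
\[
\rho_k(q)=q^{p-k}-q^p+(p-k)(1-q)q^{p-1}.
\]
\end{lem}

\begin{proof}
First let $u=[X_{t_1},\dots,X_{t_p}]$, with $t_j\in[0,T]$. By the product rule,
\[
\frac1NL_UH_u(x)=\sum_jR(X_{t_j},b(x))\prod_{i\neq j}R(X_{t_i},x)+O(1/N).
\]
Insert this into the definition of $\varrho(u)$ and apply \eqref{eq:tti}. Write the boundary terms as the integral of $\partial_t\prod_jC_N(\abs{t-t_j})$. In the $j$-th term, the contributions from $t>t_j$ cancel and those from $t<t_j$ add. Therefore, up to an error that vanishes in $L^1(\Q)$,
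\begin{equation}\label{eq:response}
\varrho(u)=\sum_j\int_0^{t_j}\big(-C_N'(r)\big)\prod_{i\neq j}C_N(\abs{t_j-r-t_i})\,dr .
\end{equation}
The right side is continuous under locally uniform convergence of uniformly Lipschitz functions. In the limit $N\to\infty$ we may thus replace $C_N$ by $C$, jointly with $q_N$.

To obtain $u_k$, take $t_j=s$ for $j\leq k$ and $t_j=(s-\theta_j)_+$ for $j>k$. Then average over $s\in[0,T]$ and over independent exponential variables $\theta_j$ of rate $\gamma$. By Lemma~\ref{lem:monotone}, $-C'(r)\,dr$ is a positive measure of mass $1-q$, so dominated convergence applies as $T\to\infty$ and then $\gamma\to0$. The terms $j\leq k$ together tend to
\[
q^{p-k}\int_0^\infty\big(-kC'C^{k-1}\big)\,dr=q^{p-k}-q^p.
\]
Each of the other $p-k$ terms tends to $(1-q)q^{p-1}$.
\end{proof}

The variance $v(u_k)$ need not be small. Indeed, the center of the state may be an exceptional point of the landscape, and the correlation may decay slowly. Taking second differences in $k$ removes both problems.

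\begin{lem}\label{lem:variance}
Let $1\leq k\leq p-1$ and $u=u_{k+1}-2u_k+u_{k-1}$. There is a constant $K'$, independent of $\gamma$ and $T$, such that $\Q\big(v(u)\leq K'/(\gamma^2T)\big)\to1$ as $N\to\infty$.
\end{lem}

\begin{proof}
We have $u=\av{[\tau,\tau,X,\dots,X,m,\dots,m]}$, and all the factors have $\norm\cdot\leq2$. In $H_u(x)$, each factor is paired with $x$. After one differentiation, at least one factor $\tau_s$ is still paired with $x$. Hence
\[
\frac{\abs{\nabla H_u(X_t)}}{\sqrt N}\lesssim A(t),\qquad\text{where}\quad A(t)=\frac1T\int_0^T\abs{R(\tau_s,X_t)}\,ds.
\]
Similarly, each term in the expansion of $\abs u^2$ pairs $\tau_s$ with $X_{s'}$, $m_{s'}$ or $\tau_{s'}$. So $\abs u^2/N\lesssim\int A\,d\omega$ for a deterministic probability measure $\omega$ on $[0,T]$.

In the limit $N\to\infty$, the overlap $R(\tau_s,X_t)$ becomes the mean over $\theta$ of $f(s)-f((s-\theta)_+)$, where $f(s)=C(\abs{s-t})$. By Lemma~\ref{lem:monotone}, $f$ has total variation at most $2$. Therefore
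\[
\int_0^\infty\abs{f(s)-f((s-\theta)_+)}\,ds\leq2\theta,
\]
and the limit of $A(t)$ is at most $2/(\gamma T)$ for every $t$. The resulting bound on $v(u)$ is a constant times $(\gamma T)^{-1}+T(\gamma T)^{-2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tap}}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:tap}}}]
In this proof we write $q$ for $q_N$. Since $\log T/T\to0$, Lemmas~\ref{lem:ibp}, \ref{lem:response} and \ref{lem:variance} show that the sequence $a_k-\beta\rho_k(q)$ has second differences $\approx0$.

Its first difference at $k=0$ is also $\approx0$. Indeed, $\rho_1=\rho_0$. Moreover $\dot m_s=\gamma\tau_s$, so that
\[
a_1-a_0=\av{J(\tau,m,\dots,m)}=\frac{H(m_T)-H(m_0)}{p\gamma TN}\approx0.
\]
Consequently,
\begin{equation}\label{eq:ak}
a_k\approx a_0+\beta\left(q^{p-k}-q^p-k(1-q)q^{p-1}\right),\qquad0\leq k\leq p.
\end{equation}
By \eqref{eq:conserved}, $a_p\approx H(X_0)/N$. The second assertion of the theorem is thus the case $k=p$ of \eqref{eq:ak}, combined with \eqref{eq:q}. The third assertion is contained in Lemma~\ref{lem:force}.

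It remains to prove the first. By \eqref{eq:tti}, $R(m_s,b(X_s))$ is asymptotic to
\[
e^{-\gamma s}C_N'(s)+\gamma\int_0^se^{-\gamma r}C_N'(r)\,dr .
\]
The second term is $O(\gamma)$, by an integration by parts. Hence $\av{R(m,b(X))}\approx0$. On the other hand,
\[
b(x)=DU(x)-\big(1-1/N+R(x,DU(x))\big)x .
\]
Let $f=R(X_0,DV(X_0))$. By Lemma~\ref{lem:force}, each of $R(m_s,DV(X_s))$, $R(X_s,DV(X_s))$ and $R(m_s,DV(m_s))$ is asymptotic to $f$. Using \eqref{eq:q}, we obtain
\[
\beta pa_{p-1}+f\approx q\,(1+\beta pa_p+f).
\]
By \eqref{eq:ak}, $qa_p-a_{p-1}\approx-(1-q)a_0+\beta(p-1)(1-q)^2q^{p-1}$. Thus
\[
(1-q)(\beta pa_0+f)\approx q+\beta^2p(p-1)(1-q)^2q^{p-1}.
\]
Since $\beta pa_0+f\approx\av{R(m,DU(m))}$, this and \eqref{eq:q} give $\av{\Gamma(m)}\approx0$.
\end{proof}

We will use the theorem in the following form.

\begin{cor}\label{cor:trivial}
Under the hypotheses of Theorem~\ref{thm:tap}, suppose that there is a $c>0$ such that, on $\Omega_N$,
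\begin{equation}\label{eq:criterion}
\Gamma(m)\leq-c\norm m^2\qquad\text{for all }\norm m\leq1 .
\end{equation}
Then
\[
\E\Big[\int\big(\abs{H/N-\beta}+\abs V/N\big)\,d\nu\ \Big|\ \Omega_N\Big]\to0.
\]
\end{cor}

\begin{proof}
Along a subsequence given by Theorem~\ref{thm:tap}, we have $\av{\norm m^2}\approx0$. Since $\cE(0)=\beta$ and $V(0)=0$, it follows that $H(X_0)/N\approx\beta$ and $V(X_0)/N\approx0$. These variables are bounded and do not depend on $\gamma$ or $T$, so they converge in $L^1(\Q)$ along the subsequence. Every sequence has such a subsequence.
\end{proof}

\section{Absence of free energy barriers}\label{sec:fast}

If $\norm m=r$ and $H(m)=NEr^p$, then, with $z=z(r)$ as in \eqref{eq:Fprime},
\begin{equation}\label{eq:Gamma}
\Gamma(m)=r^2\left(pEz-1-p(p-1)z^2\right)+(1-r^2)R(m,DV(m)).
\end{equation}

\begin{prop}\label{prop:fast}
Let $\beta\leq\beta_1$ and let $V$ be a penalty. If \eqref{eq:criterion} holds on $\Omega_N$, then $\frac1N\log\lambda_1(\beta H+V)\to0$ in probability.
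\end{prop}

\begin{proof}
Fix $s\in(0,1]$. The function $sV$ is a penalty. Let $\Gamma_s$ be defined as $\Gamma$, with $(\beta,V)$ replaced by $(s\beta,sV)$. By \eqref{eq:Gamma},
\[
\Gamma_s(m)=s\Gamma(m)-(1-s)r^2\left(1-sp(p-1)z^2\right).
\]
Since $\beta\leq\beta_1$, we have $p(p-1)z^2\leq1$. Thus $\Gamma_s$ satisfies \eqref{eq:criterion}, with the constant $sc$.

Apply Corollary~\ref{cor:trivial} to the two laws of Lemma~\ref{lem:derivative}, with the eigenfunction chosen measurably in $g$. Both $N^{-1}\int U\,d\nu$ and $N^{-1}\int U\,d\nu'$ converge to $s\beta^2$ in $L^1$, conditionally on $\Omega_N$. Therefore
\[
\E\Big[\frac1N\Big|\frac d{ds}\log\lambda_1(sU)\Big|\ \Big|\ \Omega_N\Big]\to0,
\]
where we set the derivative to zero when it does not exist. By \eqref{eq:HS}, the function $s\mapsto N^{-1}\log\lambda_1(sU)$ is Lipschitz on $\Omega_N$, uniformly in $N$. We may integrate over $s$ and use dominated convergence. Since $\lambda_1(0)=1-1/N$, the result follows.
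\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}(1)}}]
Let $\beta<\beta_{BBM}$ and $V=0$. Then $0\leq z(r)\leq z(r_c)<z_0$, so $pE_0z-1-p(p-1)z^2$ is bounded above by a negative constant. Choose $\Omega_N$ so that $\max H\leq(E_0+o(1))N$ on it. Then \eqref{eq:Gamma} gives \eqref{eq:criterion} for large $N$, and Proposition~\ref{prop:fast} applies. The case $\beta=\beta_{BBM}$ follows from \eqref{eq:HS}.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:energy}}}]
Let $U=\beta H$, and choose a maximizing starting point $x$ measurably in $g$. Under a curvature lower bound $-K$, the relative entropy $\KL(P_1(x,\cdot)\,|\,\pi_U)$ is at most a constant times $\int d(x,y)^2d\pi_U(y)$, where $d$ is the geodesic distance \cite{BGL01}. It is therefore $O(N)$.

The Fisher information of $P_t(x,\cdot)$ is the rate of decrease of its relative entropy. By convexity, the law
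\[
\nu=\frac1{T_N-1}\int_1^{T_N}P_t(x,\cdot)\,dt
\]
satisfies $I(\nu\,|\,U)\lesssim N/T_N=o(N)$. We have just seen that \eqref{eq:criterion} holds, so the result follows from Corollary~\ref{cor:trivial}.
\end{proof}

\section{Free energy barriers around the deepest wells}\label{sec:barriers}

In this section, an event holds \emph{with high probability} if its probability tends to one.

\subsection{The landscape near the ground state}\label{sec:landscape}
We begin by recalling three known facts.

The first describes $H$ near a critical point \cite{ABC13,Sub17b}. Condition on $\nabla H(x)=0$ and $H(x)=NE$. The Hessian at $x$ is then a GOE matrix with limiting spectrum $[-pE_\infty,pE_\infty]$, shifted by $-pE$. On the band $\{\sigma:R(\sigma,x)=r\}$, the Hamiltonian is $NEr^p$ plus a centered spherical mixed model. Its covariance is $N\xi_r$, as a function of the overlap in the band, where
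\[
\xi_r(t)=\big(r^2+(1-r^2)t\big)^p-r^{2p}-p(1-r^2)r^{2p-2}t .
\]

The second is the Kac--Rice formula \cite{ABC13,Sub17a}. Let $\mu_{sc}$ be the semicircle law on $[-2,2]$, and set
\[
\Theta(E)=\frac{1+\log(p-1)-E^2}2+\int\log\Big|\lambda-E\sqrt{\tfrac p{p-1}}\Big|\,d\mu_{sc}(\lambda).
\]
This function is continuous and vanishes at $E_0$. For a rotation equivariant family of events $\cA_x$ and a bounded interval $\mathcal I$, the expected number of critical points $x$ with $H(x)/N\in\mathcal I$ at which $\cA_x$ occurs is at most
\begin{equation}\label{eq:KR}
e^{N\sup_{\mathcal I}\Theta+o(N)}\ \sup_{E\in\mathcal I}\prob\big(\cA_x\mid\nabla H(x)=0,\ H(x)=NE\big)^{1/2}.
\end{equation}
To obtain this form, apply Cauchy--Schwarz to the determinant in the Kac--Rice formula. Its second moment is bounded using Gaussian concentration for $\sum_i\log(\lambda_i^2+\eps^2)$, where the $\lambda_i$ are the eigenvalues of the Hessian.

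Call a critical point \emph{$\delta$-deep} if $H(x)\geq(E_0-\delta)N$. Suppose that the conditional probability in \eqref{eq:KR} is at most $e^{-cN}$ for all $E$ near $E_0$. Then there is a $\delta>0$ such that, with high probability, $\cA_x$ occurs at no $\delta$-deep critical point. By Gaussian concentration, this applies to any fixed deviation of the top eigenvalue of the Hessian, of the maximum of $H/N$ on a given band, or of the free energy of a given band.

The third fact consists of two consequences of the Crisanti--Sommers formula \cite{Tal06,Che13}, for a mixed model $\xi$ with $\xi(0)=\xi'(0)=0$. Its limiting free energy $\cF(\xi)$ is at most $\xi(1)/2$. Equality holds if $\xi(t)+\log(1-t)+t\leq0$ on $[0,1)$ \cite[Proposition 2.3]{Tal06}. Its limiting ground state energy is
\begin{equation}\label{eq:GS}
\GS(\xi)=\min_\phi\frac12\int_0^1\Big(\xi''\phi+\frac1\phi\Big)dt,
\end{equation}
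where the minimum is over non-negative, non-increasing, concave functions $\phi$ on $[0,1]$ \cite{CS17,JT17}. By strict convexity, the minimizer is unique.

The following description of the deepest wells is essentially due to Subag \cite{Sub17a,Sub17b}. We include a short proof of the form that we need.

\begin{lem}\label{lem:wells}
For every $r_1\in(0,1)$ there are $\delta,c_0>0$ such that the following holds with high probability, where $\cX$ is the set of $\delta$-deep critical points.
\begin{enumerate}
\item Distinct points $x,x'\in\cX$ satisfy $R(x,x')\leq r_1$.
\item If $\sigma\in\cS_N$ and $H(\sigma)\geq(E_0-\delta)N$, then there is an $x\in\cX$ with
\[
H(\sigma)\leq H(x)-c_0N(1-R(\sigma,x)).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Since $E_0>E_\infty$, for small $\delta$ the Hessians at all points of $\cX$ are bounded above by a negative constant. By \eqref{eq:J}, there are then $\vartheta\in(0,1-r_1)$ and $c_0>0$ with the following property. On the cap $\{R(\cdot,x)\geq1-\vartheta\}$ around any $x\in\cX$, the function $H$ is strictly concave and the inequality in (2) holds.

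Next we claim that
\begin{equation}\label{eq:gap}
E_0r^p+\GS(\xi_r)<E_0\qquad\text{for }0<r<1 .
\end{equation}
Let $\phi$ be the minimizer in \eqref{eq:GS} for $\xi(t)=t^p$, and let $\cP(A)=\frac12\int_A(\xi''\phi+1/\phi)\,dt$, so that $\cP([0,1])=E_0$. Testing \eqref{eq:GS} for $\xi_r$ with $\phi(r^2+(1-r^2)t)/(1-r^2)$ gives
\[
\GS(\xi_r)\leq\cP([r^2,1]).
\]
Testing it for $\xi$ with $r^{p-2}\phi(r^2t)$ gives
\[
E_0<r^{-p}\cP([0,r^2]).
\]
This inequality is strict because the test function differs from $\phi$ near $t=0$. Together, the two inequalities give \eqref{eq:gap}.

By \eqref{eq:KR} and \eqref{eq:gap}, for each $r\in[r_1,1-\vartheta]$ the maximum of $H/N$ on the band at overlap $r$ around any sufficiently deep critical point is bounded away from $E_0$. By \eqref{eq:J}, the same is true for all overlaps in an interval around $r$. Cover $[r_1,1-\vartheta]$ by finitely many such intervals and decrease $\delta$. With high probability,
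\[
H(\sigma)<(E_0-\delta)N\qquad\text{whenever }x\in\cX\text{ and }R(\sigma,x)\in[r_1,1-\vartheta].
\]
Since $x$ is the only critical point in its cap, this proves (1). For (2), the connected component of $\sigma$ in $\{H\geq(E_0-\delta)N\}$ contains a local maximum $x\in\cX$. By the last display, this component lies inside the cap around $x$.
\end{proof}

\subsection{Upper bound on the spectral gap}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}(2)}}]
Let $x$ be a global maximizer of $H$. For $r\in[0,1)$ and small $\eps>0$, let
\[
Z(r)=\int_{\abs{R(\sigma,x)-r}\leq\eps}e^{\beta H(\sigma)}d\sigma .
\]By the facts recalled in Section~\ref{sec:landscape}, with high probability,
\[
\frac1N\log Z(r)=\beta E_0r^p+\frac12\log(1-r^2)+\cF(\beta^2\xi_r)+O(\eps).
\]
The right side is at most $F(r)+O(\eps)$.

For $r=r_+$ there is equality. To see this, put $y=r_+^2+(1-r_+^2)t$. Since $z$ is decreasing on $[r_+,1]$,
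\[
\beta^2\xi_{r_+}''(t)(1-t)^2=p(p-1)\,z(\sqrt y)^2\leq p(p-1)z_0^2<1 .
\]
Integrating twice gives $\beta^2\xi_{r_+}(t)+\log(1-t)+t\leq0$, as required.

For $r=0$ we have $\xi_0(t)=t^p$, so the band has the same free energy as the whole sphere, up to $O(\eps)$. Its Gibbs mass is therefore at least $e^{-O(\eps)N}$.

Let $r\in(0,r_+)$ minimize $F$ over $[0,r_+]$, and take $2\eps<\min\{r,r_+-r\}$. Let $f$ be the function of $R(\cdot,x)$ that equals $0$ below $r-\eps$, equals $1$ above $r+\eps$, and is linear in between. With $\pi=\pi_{\beta H}$, we have $\Var_\pi f\geq\pi(f=0)\,\pi(f=1)$ and $\abs{\nabla f}^2\leq1/(\eps^2N)$. Hence, with high probability,
\[
\lambda_1\leq\frac{1}{\eps^2N}\cdot\frac{Z(r)}{Z(r_+)}\,e^{O(\eps)N}\leq e^{-N(B(\beta)-O(\eps))}.\qedhere
\]
\end{proof}

\subsection{The matching lower bound}
We now fill in the deepest wells with a penalty whose oscillation is just above $NB(\beta)$, and check that no nontrivial solution of the TAP equation survives.

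\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:rate}}}]
Let $r_0=r_c/4$, and take $\delta$, $c_0$ and $\cX$ from Lemma~\ref{lem:wells} with $r_1=r_0^2/2$. Choose $\Omega_N$ so that, on it, the conclusions of that lemma hold and $\max H\leq(E_0+o(1))N$. Put
\[
G(r)=rF'(r),\qquad\kappa=\beta_{BBM}\,p\,(r_c/2)^p .
\]
At $\beta=\beta_{BBM}$, we have $G\leq0$ and $G(r_c)=G'(r_c)=0$. We may therefore choose $\omega<r_0^2/2$ so that the interval $\mathcal I=[r_c-2\omega,r_c+2\omega]$ lies in $(2r_0,1)$ and
\begin{equation}\label{eq:flat}
\abs{G'}\leq\kappa c_0\qquad\text{on }\mathcal I
\end{equation}
for all $\beta$ close to $\beta_{BBM}$. Let $\delta'=\min\{\delta,c_0\omega/2\}$. Choose $\beta_2\in(\beta_{BBM},\beta_1)$ so that, for $\beta\in(\beta_{BBM},\beta_2)$, the bound \eqref{eq:flat} holds and
\[
[r_-,r_+]\subset(r_c-\omega,r_c+\omega),\qquad\max G\leq\kappa\delta'/2 .
\]

Fix such a $\beta$ and an $\eta>0$. The function $G$ is positive exactly on $(r_-,r_+)$, and $\int_{r_-}^{r_+}G(r)\,dr/r=B(\beta)$. So there is a smooth non-decreasing function $\varphi$, vanishing on $(-\infty,2r_0]$, with
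\[
r\varphi'(r)\geq G(r)+\eta\quad\text{on }\mathcal I,\qquad\varphi(1)\leq B(\beta)+2\eta .
\]
Let $\psi$ be smooth and non-decreasing, with $\psi(t)=t$ on $[0,B(\beta)+2\eta]$ and $\psi\leq B(\beta)+3\eta$. The corresponding penalty $V$ satisfies $\osc V\leq(B(\beta)+3\eta)N$.

We verify \eqref{eq:criterion}. Write $m=r\sigma$, with $\sigma\in\cS_N$ and $H(\sigma)=NE$. For $r<1$, \eqref{eq:Gamma} reads
\[
\frac{\Gamma(m)}{1-r^2}=G(r)-\beta pr^p(E_0-E)+R(m,DV(m)).
\]
The last term is non-positive, by \eqref{eq:V}. There are three cases.

\emph{Case 1: $\abs{r-r_c}>\omega$.} Here $z(r)$ is bounded away from $z_0$ from below, so \eqref{eq:Gamma} gives $\Gamma(m)\leq-cr^2$ for some $c>0$.

\emph{Case 2: $\abs{r-r_c}\leq\omega$ and $E\leq E_0-\delta'$.} Here $\Gamma(m)/(1-r^2)\leq\kappa\delta'/2-\kappa\delta'<0$.

\emph{Case 3: $\abs{r-r_c}\leq\omega$ and $E>E_0-\delta'$.} Take $x\in\cX$ as in Lemma~\ref{lem:wells}(2), and let $d=1-R(\sigma,x)$. Then $E_0-E\geq c_0d-o(1)$, so $d\leq\omega$ for large $N$. The overlap $r'=R(m,x)$ thus lies in $\mathcal I$, and $\abs{r-r'}\leq d$. For every other $x'\in\cX$,
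\[
R(m,x')\leq r_1+\norm{\sigma-x}\leq r_1+\sqrt{2\omega}<2r_0 .
\]
Only $x$ contributes to $DV(m)$, and hence $R(m,DV(m))=-r'\varphi'(r')\leq-G(r')-\eta$. By \eqref{eq:flat},
\[
\frac{\Gamma(m)}{1-r^2}\leq G(r)-G(r')-\kappa c_0d-\eta+o(1)\leq-\eta+o(1).
\]

This proves \eqref{eq:criterion} for large $N$. By Proposition~\ref{prop:fast}, $\frac1N\log\lambda_1(\beta H+V)\to0$ in probability. By \eqref{eq:HS}, with high probability,
\[
\frac1N\log\lambda_1(\beta H)\geq-B(\beta)-4\eta .
\]
Since $\eta$ is arbitrary, this and Theorem~\ref{thm:main}(2) complete the proof.
\end{proof}

\end{document}
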